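\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Pb}{{\mathbb{P}}}
\newcommand{\PP}{{\mathcal{P}}}
\newcommand{\KK}{{\mathcal{K}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\EE}{{\mathcal{E}}}
\newcommand{\LL}{{\mathcal{L}}}
\newcommand{\BB}{{\mathfrak{B}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}

\numberwithin{equation}{section}

\begin{document}

\title[Long free paths for arbitrary scatterer configurations]{Long free paths
in a Lorentz gas with an arbitrary configuration of scatterers}
\author{Claude}
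\date{Autonomous unpublished manuscript}

\keywords{Lorentz gas; free path length; corridors; random lattices;
invariant point processes}
\subjclass[2020]{82C40; 60G55; 11H06; 37A17}

\begin{abstract}
Discs of radius $\eps$ are centered at the points of a stationary ergodic
planar configuration of density one with finite second moments. Let
$\tau_\eps$ be the free path length from a typical point in a random
direction. We prove that every limit $\Phi(t)$ of $\Pb(\eps\tau_\eps>t)$ as
$\eps\to0^+$, and more generally every limit point of the logarithmic means of
these probabilities, satisfies
\begin{equation*}
\Phi(t)=\frac{c}{t}+o\Big(\frac1t\Big)\quad\mbox{as $t\to\infty$},
\qquad 0\leq c\leq\frac1{\pi^2}.
\end{equation*}
The upper bound is the constant of the square lattice, so no crystal,
quasicrystal or disordered medium has a heavier tail. The constant $c$ is
expressed through the infinite empty strips of a limiting point process. For
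affinely invariant point processes we prove an analogous asymptotic formula in
every dimension, and the sharp bound in dimensions two, three and four. In
dimension three the random affine lattice is the only extremal process.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\PP$ be a simple, stationary and ergodic point process in $\R^2$ of
intensity one. We assume that it has \emph{finite second moments}, that is, the
number of its points in a bounded set is square integrable. For $\eps>0$ define
the billiard table and the \emph{free path length} by
\begin{equation*}
Z_\eps=\{z\in\R^2\,;\,\dist(z,\PP)>\eps\},\qquad
\tau_\eps=\inf\{\tau\geq0\,;\,\tau e\notin Z_\eps\},
\end{equation*}
where the unit vector $e$ is uniformly distributed and independent of $\PP$.
By stationarity the origin is a typical point of the plane. Put
\begin{equation*}
\Phi_\eps(t)=\Pb(\eps\tau_\eps>t),\qquad t>0.
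\end{equation*}
The hypotheses are met by the Poisson process, by periodic sets and
quasicrystals translated at random, and by any ergodic measure on the
translation hull of a uniformly discrete set of uniform density one.

For the Poisson process $\Phi_\eps(t)\to e^{-2t}$. The periodic case is quite
different. Boca, Gologan and Zaharescu \cite{BGZ} answered a question of Sinai
by finding all the moments of the free path length of a particle issued from a
point of $\Z^2$; in that problem the rescaled length is bounded. From a typical
point it has a tail of order $1/t$, as Bourgain, Golse and Wennberg \cite{BGW}
proved. Caglioti and Golse \cite{CG} identified the tail as $1/(\pi^2t)$, in our
normalization, for the logarithmic means
\begin{equation}\label{1.1}
\frac1{\vert\ln\delta\vert}\int_\delta^1\Phi_\eps(t)\,\frac{d\eps}{\eps},
\qquad\delta\to0^+.
\end{equation}
Boca and Zaharescu \cite{BZ} removed the averaging and computed the limit law.
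Marklof and Str\"ombergsson \cite{MS1}, \cite{MS2} treated lattices in every
dimension.

Limit laws are now also known for quasicrystals \cite{MS3} and for unions of
lattices \cite{MS4}, and there is a general kinetic theory \cite{MS5}. Tails
for particular aperiodic sets are studied in \cite{MS4}, \cite{KSS} and, for
the related gaps between directions, in \cite{HSY}. The rigorous asymptotic
formulas depend on an explicit description of the limit by a space of lattices.
No such description is available in general. Even the classification of the
affinely invariant point processes, asked for by Marklof, is open (see
\cite{RSW}, \cite{FM}).

This paper determines how heavy the tail can be when nothing is known about
the structure of the scatterers. By a \emph{limit law} of $\PP$ we mean a
pointwise limit $\Phi$ of \eqref{1.1} along a sequence $\delta\to0^+$. We shall
see that every sequence has a subsequence along which such a limit exists. If
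$\Phi_\eps$ itself converges, then its limit is the only limit law.

\begin{thm}\label{T1.1}
For every $\PP$ as above and every limit law $\Phi$ of $\PP$, the limit
$c=\lim_{t\to\infty}t\,\Phi(t)$ exists, and
\begin{equation*}
0\leq c\leq\frac1{\pi^2}.
\end{equation*}
\end{thm}

By \cite{CG} and \cite{BZ} the bound is attained for $\Z^2$. The theorem also
controls the density of the limit law and the average length of a trajectory
stopped at time $T$.

\begin{cor}\label{C1.2}
With $\Phi'$ denoting the right derivative, one has as $t,T\to\infty$
\begin{equation*}
-\Phi'(t)=\frac{c+o(1)}{t^2},\qquad
\int_0^T\Phi(t)\,dt=(c+o(1))\ln T.
\end{equation*}
\end{cor}

Theorem \ref{T1.1} will be deduced from two results on point processes, which
we formulate in any dimension $d\geq2$. Points of $\R^d$ are written
$z=(x,v)\in\R\times\R^{d-1}$, and
\begin{equation*}
u_s(x,v)=(x+s\cdot v,v),\qquad a_\lambda(x,v)=(\lambda^{1-d}x,\lambda v),
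\qquad s\in\R^{d-1},\ \lambda>0.
\end{equation*}
Let $\KK_d$ be the class of point processes $\omega$ in $\R^d$, multiple points
being allowed, whose law is invariant under the translations, the shears $u_s$
and the maps $a_\lambda$, and for which
\begin{equation}\label{1.2}
\E\,\omega(f)=\int f,\qquad \Var\omega(f)\leq\int\vert f\vert^2,
\qquad f\in C_c(\R^d).
\end{equation}
Every limit law has the form $\Phi(t)=\Pb\big(\omega((-1,1)\times(0,t))=0\big)$
for some $\omega\in\KK_2$ (Lemma \ref{L6.1}).

We call $\omega$ \emph{affinely invariant of density one} if it is simple, has
finite second moments, has asymptotic density one almost surely, and its law is
invariant under $\ASL_d(\R)=\SL_d(\R)\ltimes\R^d$. Such processes belong to
$\KK_d$. Examples are the Poisson process and the \emph{random affine lattice},
whose law is the invariant probability measure on $\ASL_d(\R)/\ASL_d(\Z)$. The
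limit processes of quasicrystals have the same symmetry \cite{MS3}, \cite{RSW}.

A \emph{corridor} of $\omega$, of slope $s$ and width $g$, is a slab
\begin{equation*}
S(s,b,g)=\{(x,v)\,;\,b<x-s\cdot v<b+g\}
\end{equation*}
which contains no point of $\omega$ and is maximal with this property. For
$\omega\in\KK_d$ the parameters of the corridors form a point process with
intensity measure
\begin{equation}\label{1.3}
\kappa\,g^{-d-2}\,ds\,db\,dg
\end{equation}
for some constant $0\leq\kappa<\infty$ (Lemma \ref{L2.3}). The next theorem
says that, to leading order, every large convex hole lies in a corridor. We
write $\vert\cdot\vert$ for volume and $A^\circ$ for the polar body of $A$.

\begin{thm}\label{T1.3}
For every $d\geq2$, every $\omega\in\KK_d$ and every nonempty bounded open
convex set $K\subset\R^d$, one has
\begin{equation*}
\lim_{R\to\infty}R^d\,\Pb\big(\omega(RK)=0\big)
=\kappa\,\frac{\vert(K-K)^\circ\vert}{2(d+1)}.
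\end{equation*}
\end{thm}

The random affine lattice has $\kappa=1/\zeta(d)$, the density of the primitive
lattice vectors. This turns out to be the largest possible value.

\begin{thm}\label{T1.4}
If $d\in\{2,3,4\}$ and $\omega\in\KK_d$, then $\kappa\leq1/\zeta(d)$.
\end{thm}

\begin{thm}\label{T1.5}
If $\omega$ is affinely invariant of density one in $\R^3$ and
$\kappa=1/\zeta(3)$, then $\omega$ is the random affine lattice.
\end{thm}

There is no such uniqueness in the plane; see the end of Section 2. In
dimension three a free path corresponds to an empty cylinder. The cylinder $K$
of radius one and length one has $\vert(K-K)^\circ\vert=\pi/6$, so the last
three theorems and affine invariance give the following statement. Its constant
is the one found for lattices in \cite[Theorem 1.13]{MS2}.

\begin{cor}\label{C1.6}
Let $\omega$ be affinely invariant of density one in $\R^3$, and let $\Phi(t)$
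be the probability that it avoids a cylinder of radius one and length $t$. Then
$\lim_{t\to\infty}t\,\Phi(t)$ exists and is at most $\pi/(48\zeta(3))$, with
equality exactly for the random affine lattice.
\end{cor}

The link between long flights and corridors is classical for periodic tables
with scatterers of fixed size. It appears in Bleher's work \cite{Ble}, and the
general formula was conjectured by Dettmann \cite{Det} and proved by N\'andori,
Sz\'asz and Varj\'u \cite{NSV}. Those arguments use periodicity. Without it,
the standard tool is Chebyshev's inequality, as in \cite{AM} and \cite{Ath}. It
gives $\Phi(t)\leq1/(2t)$, but neither an asymptotic formula nor the sharp
constant.

For Theorem \ref{T1.3} we show that the long holes which do not lie in a
corridor occupy a set of small density. The Fourier computation behind the
velocity averaging lemmas \cite{GLPS} then shows that they are negligible. For
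Theorem \ref{T1.4} we put a bump across each corridor and add up the bumps. The
sum vanishes at every point of $\omega$, while bumps with different slopes are
orthogonal once their means are removed. A comparison with \eqref{1.2} bounds
$\kappa$, and we choose the bumps so that nothing is lost for lattices. Test
functions vanishing at the nodes are a standard source of lower bounds for
quadrature rules (see \cite{BCC}), and sums of orthogonal test functions go
back to Roth \cite{Roth}. The product form of the pair measure in Section 4 is
familiar from the theory of line processes \cite{Kri}.

Two questions are not settled here. We do not know whether Theorem \ref{T1.4}
holds for $d\geq5$. Also, Corollary \ref{C1.6} applies to a three-dimensional
Lorentz gas only when its limit process is affinely invariant, whereas Theorem
\ref{T1.1} needs no assumption of this kind.

\section{Spectral measures and corridors}

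We write $f\ll g$ for $f=O(g)$, $B_R$ for the ball of radius $R$ about the
origin, and $Q=(-\frac12,\frac12)^{d-1}$. For $A\subset\R^d$ and $L\geq1$ set
\begin{equation*}
A_L=\{(x,Lv)\,;\,(x,v)\in A\},\qquad
D=\{(x,v)\,;\,\vert x\vert<1,\ \vert v\vert<1\}.
\end{equation*}
The Fourier transform is
$\hat f(\xi,\eta)=\int f(x,v)e^{-2\pi i(\xi x+\eta\cdot v)}\,dx\,dv$.
Probability spaces are taken complete, so that projections of Borel sets are
measurable. We refer to \cite{DVJ} for Campbell's formula, spectral measures,
weak convergence, and the mean and pointwise ergodic theorems for point
processes.

By approximation, \eqref{1.2} extends to bounded measurable $f$ with compact
support. Hence for $\omega\in\KK_d$ and bounded Borel sets $A$,
\begin{equation}\label{2.1}
\Pb(\omega(A)=0)\leq\frac1{\vert A\vert}.
\end{equation}

\begin{lem}\label{L2.1}
Let $\omega$ be a simple stationary point process in $\R^d$ with finite second
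moments and almost sure density one. Define the measure $\rho$ by
\begin{equation*}
\E\sum_{\substack{p,p'\in\omega\\p\neq p'}}F(p,p'-p)=\iint F(y,z)\,dy\,\rho(dz).
\end{equation*}
Then $\rho(\{0\})=0$, and $R^{-d}\rho(R\,\cdot)$ converges vaguely to Lebesgue
measure as $R\to\infty$. If $\omega$ is affinely invariant, then
$\omega\in\KK_d$.
\end{lem}

\begin{proof}
The first assertion is clear. For $f\in C_c(\R^d)$ the mean ergodic theorem
gives $R^{-d}\sum_pf(p/R)\to\int f$ in $L^2$. The expectation of a product of
two such sums yields
\begin{equation*}
R^{-d}\int h(z/R)\,\rho(dz)\to\int h,\qquad h(z)=\int f_1(y)f_2(y+z)\,dy.
\end{equation*}
Every function in $C_c(\R^d)$ is a uniform limit of such $h$ with a common
compact support, which proves vague convergence. In the affinely invariant case
$\rho$ is $\SL_d(\R)$-invariant, hence a multiple of Lebesgue measure. The
multiple must be one, and \eqref{1.2} follows with equality.
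\end{proof}

\begin{lem}\label{L2.2}
Let $\beta\in C_c^\infty(\R^{d-1})$, let $\chi\in C_c^\infty(\R)$ satisfy
$\hat\chi(\xi)=O(\vert\xi\vert^d)$, and put
\begin{equation*}
f_{s,L}(x,v)=L^{1-d}\chi(x-s\cdot v)\beta(v/L).
\end{equation*}
Then for every stationary point process $\omega'$ and every $L\geq1$,
\begin{equation*}
\int_Q\E\,\vert\omega'(f_{s,L})\vert^2\,ds
\ll_{\chi,\beta}L^{1-d}\,\E\,\omega'([0,1]^d)^2.
\end{equation*}
\end{lem}

\begin{proof}
We may assume that $m=\E\,\omega'([0,1]^d)^2$ is finite. There is then a
measure $\sigma$ with $\E\vert\omega'(f)\vert^2=\int\vert\hat f\vert^2d\sigma$
for $f\in C_c^\infty(\R^d)$. Taking for $f$ a fixed bump multiplied by a
character, we see that every unit cube has $\sigma$-measure $O(m)$. Now
$\hat f_{s,L}(\xi,\eta)=\hat\chi(\xi)\hat\beta(L(\eta+\xi s))$. This vanishes
for $\xi=0$, and for $\xi\neq0$ the substitution $y=L(\eta+\xi s)$ gives
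\begin{equation*}
\int_Q\vert\hat f_{s,L}(\xi,\eta)\vert^2ds
\leq\frac{\vert\hat\chi(\xi)\vert^2}{(L\vert\xi\vert)^{d-1}}
\int\limits_{\vert y\vert\geq\vert\eta\vert-\sqrt d\vert\xi\vert}
\hspace{-12pt}\vert\hat\beta(y)\vert^2dy
\ll\frac{L^{1-d}}{(1+\vert\xi\vert)^2(1+\vert\eta\vert)^d}.
\end{equation*}
It remains to sum over unit cubes.
\end{proof}

In the rest of this section $\omega\in\KK_d$. By \eqref{2.1} and the
Borel--Cantelli lemma, almost surely $\omega$ meets $nB$ for all large integers
$n$, for every ball $B$ with rational center and radius. Therefore $\omega$
meets every half-space. It follows that every empty slab $S(s,b,g)$ is
contained in a unique corridor. Distinct corridors of the same slope are
disjoint. The two hyperplanes which bound a corridor are called its
\emph{walls}.

\begin{lem}\label{L2.3}
The parameters $(s,b,g)$ of the corridors have intensity measure \eqref{1.3},
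with $\kappa<\infty$.
\end{lem}

\begin{proof}
Fix $r,R>0$, and let $N$ be the number of corridors with slope
$\vert s_0\vert\leq R$ which contain the segment $[-2r,2r]\times\{0\}$. These
corridors have distinct slopes. The one of slope $s_0$ contains $u_s(rD_L)$
whenever $\vert s-s_0\vert<1/L$. Hence
\begin{equation*}
N\ll\liminf_{L\to\infty}L^{d-1}
\big\vert\{s\,;\,\vert s\vert\leq R+1,\ \omega(u_s(rD_L))=0\}\big\vert,
\end{equation*}
and $\E N<\infty$ by Fatou's lemma and \eqref{2.1}. Using finitely many
translates of the segment, we see that the intensity measure is finite on
compact subsets of $\R^{d-1}\times\R\times(0,\infty)$.

Shears translate $s$, and translations in $x$ translate $b$. So the measure has
the form $ds\,db\,n(dg)$. The map $a_\lambda$ sends $(s,b,g)$ to
$(\lambda^{-d}s,\lambda^{1-d}b,\lambda^{1-d}g)$. This forces
$n(\mu A)=\mu^{-d-1}n(A)$ for all $\mu>0$, which proves the lemma.
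\end{proof}

\begin{lem}\label{L2.4}
Almost surely, for every wall $\{x=y_0+s\cdot v\}$ of every corridor and every
$r>0$, the set
\begin{equation*}
Y=\{v\,;\,(x,v)\in\omega\mbox{ for some $x$ with }
\vert x-y_0-s\cdot v\vert<r\}
\end{equation*}
is nonempty and satisfies $\dist(v,Y)=o(\vert v\vert)$ as
$\vert v\vert\to\infty$.
\end{lem}

\begin{proof}
The set $Y$ is nonempty because corridors are maximal. It suffices to treat a
fixed $r$, and the corridors $C$ with $(s,g)$ in a fixed compact set. Summing
over these, define a finite measure on pairs $(\omega,C)$ by
$\mathfrak m(F)=\E\sum_{C\ni0}F(\omega,C)$. Stationarity gives, for $H\geq0$,
\begin{equation}\label{2.2}
\E\sum_C\int_CH(\omega-z,C-z,z)\,dz=\iint H(\omega,C,z)\,dz\,d\mathfrak m.
\end{equation}
For $h\in\R^{d-1}$ put $T_h(\omega,C)=(\omega-(s\cdot h,h),C)$, where $s$ is
the slope of $C$. Apply \eqref{2.2} to $H=F(T_h(\omega,C))f(z)$, with $f$ a
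probability density. Since $C$ is invariant under translation by
$(s\cdot h,h)$, a change of variable on the left replaces $H$ by
$F(\omega,C)f(z-(s\cdot h,h))$. Thus $\mathfrak m(F\circ T_h)=\mathfrak m(F)$.

Under $\mathfrak m$, the set $Y$ attached to either wall is therefore a
stationary nonempty random subset of $\R^{d-1}$. By the pointwise ergodic
theorem, its unit neighborhood has one and the same positive density along the
dilates of all boxes with rational vertices. This implies
$\dist(v,Y)=o(\vert v\vert)$ for $\mathfrak m$-almost every pair. The property
is translation invariant and every corridor contains a rational point, so
almost surely it holds for all corridors.
\end{proof}

We end with some examples. The corridors of a translated lattice are the slabs
between consecutive lattice hyperplanes. They correspond to the primitive
vectors $w=(1,-s)/g$ of the dual lattice, each of which gives $1/g$ corridors
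per unit length in $b$. Note that
\begin{equation}\label{2.3}
dw=g^{-d-1}\,dg\,ds.
\end{equation}
Siegel's formula \cite{Sie} states that the primitive vectors of a random
lattice of covolume $1/\Delta$ have intensity measure $\Delta\,dw/\zeta(d)$.
Hence $\kappa=1/\zeta(d)$ for the random affine lattice.

Next take the union of two independent uniform translates of one random lattice
of covolume two. Each slab is now cut in a uniformly distributed ratio
$\gamma:(1-\gamma)$, and so
\begin{equation*}
\kappa=\frac2{\zeta(d)}\int_0^1\big(\gamma^{d+1}+(1-\gamma)^{d+1}\big)\,d\gamma
=\frac4{(d+2)\zeta(d)}.
\end{equation*}
For $d=2$ this process is extremal as well.

\section{The probability of a large convex hole}

In this section we prove Theorem \ref{T1.3}. We may assume that $0\in K$. Put
\begin{equation*}
p(L)=\Pb(\omega(K_L)=0),\qquad J(K)=\frac{\vert(K-K)^\circ\vert}{2(d+1)}.
\end{equation*}
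If $R^d=L^{d-1}$, then $RK=a_\lambda K_L$ with $\lambda=L^{-1/d}$. So we must
show that $L^{d-1}p(L)\to\kappa J(K)$ as $L\to\infty$.

Let $w_K(s)$ be the length of the range of $x-s\cdot v$ on $K$. Writing dual
vectors as $\xi(1,-s)$, we find
$\vert(K-K)^\circ\vert=\frac2d\int w_K(s)^{-d}ds$. By Lemma \ref{L2.3}, the
expected number of corridors containing $K_L$ is therefore
\begin{equation}\label{3.1}
\kappa\iint\big(g-w_K(Ls)\big)_+\,\frac{dg\,ds}{g^{d+2}}
=\frac{\kappa L^{1-d}}{d(d+1)}\int\frac{ds}{w_K(s)^d}=\kappa J(K)L^{1-d}.
\end{equation}

We begin with the lower bound. By shear invariance $p(L)=\E\vert A(L)\vert$,
where $A(L)=\{s\in Q\,;\,\omega(u_sK_L)=0\}$. A corridor $S(s_0,b,g)$ contains
$u_sK_L$ exactly when $L(s_0-s)$ lies in the bounded set
\begin{equation*}
\Sigma(b,g)=\{s'\,;\,K\subset S(s',b,g)\}.
\end{equation*}
The corridors for which this set is nonempty contain the origin, so their
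slopes are distinct. Consequently
\begin{equation*}
\liminf_{L\to\infty}L^{d-1}\vert A(L)\vert\geq\sum\vert\Sigma(b,g)\vert,
\end{equation*}
the sum being over the corridors with $s_0\in Q$. By the computation in
\eqref{3.1}, the sum has expectation $\kappa J(K)$. Fatou's lemma gives
\begin{equation}\label{3.2}
\liminf_{L\to\infty}L^{d-1}p(L)\geq\kappa J(K).
\end{equation}

For the upper bound fix $0<\gamma<1$, put $K'=\gamma K$, and choose $r>0$ with
\begin{equation*}
rD\subset K',\qquad K'+rD\subset K.
\end{equation*}
Call $(y,s)\in\R^d\times Q$ \emph{bad for $L$} if $\omega$ avoids $y+u_sK_L$
but no corridor contains $y+u_sK'_L$. The probability $q(L)$ of this event does
not depend on $(y,s)$, and \eqref{3.1} gives
\begin{equation}\label{3.3}
p(L)\leq\gamma^{-d}\kappa J(K)L^{1-d}+q(L).
\end{equation}
Let $\BB_L$ be the union of the sets $y+u_sK'_L$ over all bad pairs. This
random open set is stationary jointly with $\omega$.

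\begin{lem}\label{L3.1}
Almost surely, every bounded set is disjoint from $\BB_L$ for all large $L$.
\end{lem}

\begin{proof}
Fix $\omega$ which meets every half-space and satisfies the conclusion of Lemma
\ref{L2.4}. Suppose that along a sequence $L\to\infty$ there are bad pairs
$(y,s)$ and points $z=(x_1,v_1)\in y+u_sK'_L$ which remain bounded. We pass to
subsequences freely, and so assume that $z\to z_*$ and $s\to s_*$. After a
fixed shear we may suppose that $s_*=0$.

The sets $z+u_s(rD_L)$ contain no point of $\omega$. Every point of the open
slab of slope zero and half-width $r$ about $z_*$ belongs to these sets for
large $L$. Hence this slab lies in a corridor $C=\{b<x<b+g\}$, and $z\in C$ for
large $L$. The convex set $y+u_sK'_L$ is not contained in $C$. It therefore
meets a wall $\{x=y_0\}$, which we may take independent of $L$, at a point
$z'=(y_0,v_2)$ with $\vert v_2\vert\ll L$.

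Suppose first that $L\vert s\vert$ is bounded. For some constant $c_1>0$ the
empty set $z'+u_s(rD_L)$ contains
\begin{equation*}
\{\vert x-y_0\vert<r/2,\ \vert v-v_2\vert<c_1L\}.
\end{equation*}
This contradicts Lemma \ref{L2.4}.

Suppose next that $L\vert s\vert\to\infty$. Put
$h=(y_0-x_1)s/\vert s\vert^2$, so that $x_1+s\cdot h=y_0$ and
$\vert h\vert\leq g/\vert s\vert=o(L)$. For large $L$ the empty set
$z+u_s(rD_L)$ contains
\begin{equation*}
\Big\{\vert x-y_0\vert<\frac r2,\ \vert v-v_1-h\vert<\frac r{2\vert s\vert}\Big\}.
\end{equation*}
Since $s\to0$ and $\vert v_1+h\vert\ll1/\vert s\vert$, this again contradicts
Lemma \ref{L2.4}.
\end{proof}

\begin{lem}\label{L3.2}
One has $q(L)=o(L^{1-d})$ as $L\to\infty$.
\end{lem}

\begin{proof}
Choose smooth real functions $\chi_1$ on $\R$ and $\beta$ on $\R^{d-1}$, each
of integral one and supported in the open ball of radius $r$. For $M\geq1$ put
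$\chi_M(x)=M^{-1}\chi_1(x/M)$, and define $\chi$ by
\begin{equation*}
\hat\chi=\hat\chi_1\,(1-\hat\chi_M)^d.
\end{equation*}
Then $\chi$ is smooth, is supported in $\vert x\vert<r_M:=(dM+1)r$, and
satisfies $\hat\chi(\xi)=O_M(\vert\xi\vert^d)$. Moreover
\begin{equation*}
\int(\chi_1-\chi)=1,\qquad\int(\chi_1-\chi)^2\ll\int\chi_M^2\ll\frac1M.
\end{equation*}
Let $f_{s,L}$ be as in Lemma \ref{L2.2}, and let $f^1_{s,L}$ be the same
expression with $\chi_1$ in place of $\chi$. By \eqref{1.2}, the random
variable $\omega(f^1_{s,L}-f_{s,L})$ has mean one and variance $O(L^{1-d}/M)$.
It is therefore at least $\frac12$ outside an event of probability
$O(L^{1-d}/M)$.

Let $\omega_L$ be the restriction of $\omega$ to the $r_M$-neighborhood of
$\BB_L$. If $(0,s)$ is bad, then $\omega(f^1_{s,L})=0$. Also $\BB_L$ then
contains the disc $\{x=s\cdot v,\ \vert v\vert<rL\}$, so that
$\omega(f_{s,L})=\omega_L(f_{s,L})$. Averaging over $s\in Q$ and applying Lemma
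\ref{L2.2} to the stationary process $\omega_L$, we obtain
\begin{equation*}
\begin{split}
q(L)&\leq O\Big(\frac{L^{1-d}}M\Big)+4\int_Q\E\,\omega_L(f_{s,L})^2\,ds\\
&\leq L^{1-d}\Big(O\Big(\frac1M\Big)+O_M\big(\E\,\omega_L([0,1]^d)^2\big)\Big).
\end{split}
\end{equation*}
For fixed $M$ the last expectation tends to zero, by Lemma \ref{L3.1} and
dominated convergence. We finish by letting $M\to\infty$.
\end{proof}

Theorem \ref{T1.3} follows from \eqref{3.2}, \eqref{3.3} and Lemma \ref{L3.2}
on letting $\gamma\to1$.

\section{The intensity of the corridors}

Throughout this section $\omega\in\KK_d$. Fix $m\geq1$ and numbers
$c_0,\dots,c_m\geq0$, and put
\begin{equation*}
P(\xi)=\sum_{j=0}^mc_j(2\pi\xi)^{2j},\quad
\EE(\varphi)=\sum_{j=0}^mc_j\int_\R(\varphi^{(j)})^2,\quad
I=\int_\R\frac{\vert\xi\vert^{d-1}}{P(\xi)}\,d\xi.
\end{equation*}
We assume that $I<\infty$. For $G>1$ let $\CC_G$ be the set of corridors with
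$s\in Q$ and $1/G\leq g\leq G$.

A \emph{test family} assigns to each $C=S(s,b,g)\in\CC_G$ a real function
$\varphi_C$, supported in $[-1,g+1]$, such that
\begin{equation}\label{4.1}
\varphi_C(y)\leq0\qquad\mbox{for $y\notin(0,g)$}.
\end{equation}
We require that the $\varphi_C$ be uniformly bounded in $W^{m,\infty}(\R)$,
depend measurably on $(\omega,C)$, and be unchanged when $\omega$ and $C$ are
translated together. Set
\begin{equation*}
U_s(y)=\sum_{\substack{C\in\CC_G\\ \text{of slope }s}}\varphi_C(y-b),\qquad
\LL=\E\sum_s\int_0^1\Big(2U_s-\sum_{j=0}^mc_j\big(U_s^{(j)}\big)^2\Big)dy.
\end{equation*}
At any $y$ only $O_G(1)$ terms of $U_s(y)$ are nonzero. So Lemma \ref{L2.3}
shows that $\LL$ converges absolutely.

\begin{lem}\label{L4.1}
Every test family satisfies $\LL\leq I$.
\end{lem}

\begin{proof}
Constants may depend on $G$ and on the family. Let $n(R)$ be the number of
$C\in\CC_G$ with $\vert b\vert\leq R$. By the ergodic theorem, $n(R)/(2R)$
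converges almost surely to a finite limit $\lambda$. The slopes are bounded, so
$\lambda$ is invariant under all translations. By dominated convergence it
suffices to prove the lemma after discarding all corridors on the event
$\{\lambda>\lambda_0\}$, with $\lambda_0$ an arbitrary constant. We do so.

\emph{Pairs of corridors.} Put $\tilde C=S(s,b-1,g+2)$. For $\vartheta>0$
consider the ordered pairs $(C,C')$ with $\vert s-s'\vert\geq\vartheta$. Let
$N_\vartheta(z)$ be the number of those with $z\in\tilde C\cap\tilde C'$, and
let $n_\vartheta(R)$ be the number of those with
$\vert b\vert,\vert b'\vert\leq R$. The set $\tilde C\cap\tilde C'$ is a
neighborhood of a flat of codimension two, with cross-section bounded above and
below in terms of $\vartheta$. If $\vert b\vert,\vert b'\vert\leq R$, this flat
passes within $O_\vartheta(R)$ of the origin. So for $R\geq1$ and a suitable
$A=A(\vartheta)$,
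\begin{equation}\label{4.2}
\int_{B_R}N_\vartheta\ll_\vartheta R^{d-2}n(AR)^2,\qquad
R^{d-2}n_\vartheta(R)\ll_\vartheta\int_{B_{AR}}N_\vartheta.
\end{equation}
By the first estimate, the spatial averages of $N_\vartheta$ are eventually
bounded by a deterministic constant. The ergodic theorem, applied to
truncations of $N_\vartheta$, gives $\E N_\vartheta(0)<\infty$. The second
estimate then shows that the variables $R^{-2}n_\vartheta(R)$ are uniformly
integrable.

When $s\neq s'$, translations act transitively on $(b,b')\in\R^2$ and fix the
other data $(s,s',g,g',\varphi_C,\varphi_{C'})$. The intensity measure of the
pairs with distinct slopes thus has the form $db\,db'\,d\Pi$, where $\Pi$ is a
measure on the other data. Since $n_\vartheta(R)\leq n(R)^2$, uniform
integrability gives
\begin{equation*}
\Pi(\vert s-s'\vert\geq\vartheta)
=\lim_{R\to\infty}\frac{\E\,n_\vartheta(R)}{4R^2}\leq\lambda_0^2.
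\end{equation*}
Letting $\vartheta\to0$, we find that $\Pi$ is finite. In particular, the
number of slabs $\tilde C$ meeting a given ball is square integrable.

\emph{The spectrum of the sum.} It follows that
\begin{equation*}
U(x,v)=\sum_sU_s(x-s\cdot v)
\end{equation*}
is a stationary random field, continuous in $L^2$. Its correlation function is
\begin{equation*}
\E\,U(0)U(x,v)=\E\sum_sU_s(0)U_s(x-s\cdot v)
+\int\Big(\int\varphi_C\Big)\Big(\int\varphi_{C'}\Big)d\Pi.
\end{equation*}
The second term is constant. The first is positive definite, so it is the
Fourier transform of a positive measure $\sigma$. Differentiation in $x$, after
a mollification, gives
\begin{equation*}
\int P(\xi)\,d\sigma(\xi,\eta)
=\E\sum_s\int_0^1\sum_{j=0}^mc_j\big(U_s^{(j)}\big)^2dy=:W.
\end{equation*}
Thus $\LL=2\,\E U(0)-W$, and the spectral measure of $U$ agrees with $\sigma$
away from the origin. That measure is carried by the cone
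\begin{equation*}
\Gamma=\{(\xi,-\xi s)\,;\,\xi\in\R,\ s\in\overline Q\}.
\end{equation*}
Indeed, a Schwartz function $f$ with $\hat f=0$ on $\Gamma$ has integral zero
over every hyperplane with slope in $Q$, and hence $f*U=0$.

\emph{Comparison with $\omega$.} Let $k_\delta$ be an even smooth probability
density supported in $B_\delta$, where $\delta<1$, and put $X=k_\delta*\omega$.
By \eqref{1.2}, $\E X(0)=1$ and the spectral measure of $X-1$ is at most
Lebesgue measure. In particular it has no atom at the origin. Since
$\int_\Gamma P(\xi)^{-1}d\xi\,d\eta=I$, the Cauchy--Schwarz inequality in the
spectral representation gives
\begin{equation}\label{4.3}
\vert\Cov(U(0),X(0))\vert\leq\sqrt{WI}.
\end{equation}

On the other hand, \eqref{4.1} implies that $U(p)\leq0$ at every point $p$ of
$\omega$. If also $\vert p\vert\leq\delta$, then $U(0)\leq O(\delta N(p))$,
where $N(p)$ is the number of slabs $\tilde C$ meeting $p+B_1$. By Campbell's
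formula and square integrability,
\begin{equation*}
\E\sum_{p\in\omega}k_\delta(p)N(p)=\E\sum_{p\in\omega\cap[0,1]^d}N(p)<\infty.
\end{equation*}
Hence $\E\,U(0)X(0)\leq O(\delta)$, that is,
$\Cov(U(0),X(0))\leq-\E U(0)+O(\delta)$. We let $\delta\to0$ and use
\eqref{4.3} to obtain $2\,\E U(0)\leq2\sqrt{WI}\leq W+I$.
\end{proof}

Suppose that $\varphi_C=\varphi_g$ depends only on the width and is supported
in $[0,g]$. The terms of $U_s$ then do not overlap, and Lemmas \ref{L2.3} and
\ref{L4.1} give
\begin{equation}\label{4.4}
\LL=\kappa\int_{1/G}^G\Big(2\int\varphi_g-\EE(\varphi_g)\Big)
\frac{dg}{g^{d+2}}\leq I.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1.4}]
Let first $d=2$ or $d=4$. Fix $\varphi\in C_c^\infty(0,1)$, and take
\begin{equation*}
P(\xi)=G^{-d}+(2\pi\xi)^d+G^{-2}(2\pi\xi)^{d+2},\qquad
\varphi_g(y)=g^d\varphi(y/g).
\end{equation*}
Then $I=4(2\pi)^{-d}\ln G+O(1)$. With
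$T(\varphi)=2\int\varphi-\int(\varphi^{(d/2)})^2$ we have
\begin{equation*}
2\int\varphi_g-\EE(\varphi_g)
=g^{d+1}\Big(T(\varphi)+O_\varphi\big((g/G)^d+(gG)^{-2}\big)\Big).
\end{equation*}
So the left side of \eqref{4.4} is $2\kappa T(\varphi)\ln G+O(1)$. Letting
$G\to\infty$ gives
\begin{equation*}
\kappa\,T(\varphi)\leq2(2\pi)^{-d}.
\end{equation*}
By density this holds for all $\varphi\in H_0^{d/2}(0,1)$. For $d=2$ the
function $y(1-y)/2$ has $T=\frac1{12}$, whence $\kappa\leq6/\pi^2$. For $d=4$
the function $y^2(1-y)^2/24$ has $T=\frac1{720}$, whence $\kappa\leq90/\pi^4$.

Now let $d=3$. Take $P(\xi)=(2\pi\xi)^2+(2\pi\xi)^4$, for which $I<\infty$, and
put
\begin{equation}\label{4.5}
\varphi_g(y)=\sum_{n\neq0}\frac{1-\cos(2\pi ny/g)}{P(n/g)}
\qquad\mbox{for $0\leq y\leq g$},
\end{equation}
with $\varphi_g=0$ elsewhere. Both $\varphi_g$ and $\varphi_g'$ vanish at $0$
and at $g$. On $(0,g)$ one has
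\begin{equation}\label{4.6}
\varphi_g''(y)=\sum_{n\neq0}\frac{\cos(2\pi ny/g)}{1+(2\pi n/g)^2}
=\frac g2\cdot\frac{\cosh(y-g/2)}{\sinh(g/2)}-1.
\end{equation}
Thus $\varphi_g\in W^{2,\infty}(\R)$, and $\varphi_g^{(4)}-\varphi_g''=1$ on
$(0,g)$. Integration by parts gives
\begin{equation*}
\EE(\varphi_g)=\int\varphi_g=g\sum_{n\neq0}\frac1{P(n/g)}.
\end{equation*}
Substituting $\xi=\vert n\vert/g$ in the $n$th term, we find that as
$G\to\infty$
\begin{equation}\label{4.7}
\LL\to\kappa\sum_{n\neq0}\int_0^\infty\frac{dg}{g^4P(n/g)}
=\kappa\sum_{n\neq0}\frac1{\vert n\vert^3}\int_0^\infty\frac{\xi^2d\xi}{P(\xi)}
=\kappa\,\zeta(3)\,I.
\end{equation}
Together with \eqref{4.4} this proves $\kappa\leq1/\zeta(3)$.
\end{proof}

\section{The case of equality in dimension three}

We keep $P(\xi)=(2\pi\xi)^2+(2\pi\xi)^4$ and the test family \eqref{4.5}. Its
second derivative jumps at a wall, unless a corridor of the same width begins
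there. We show that such a jump would allow us to increase $\LL$.

\begin{lem}\label{L5.1}
Let $\omega\in\KK_3$ have $\kappa=1/\zeta(3)$. Then almost surely each wall of
each corridor is also a wall of a second corridor of the same width.
\end{lem}

\begin{proof}
Put $\gamma(g)=\frac g2\coth\frac g2-1$ and $\gamma(0)=0$. This function is
continuous and strictly increasing. By \eqref{4.6}, $\varphi_g''$ tends to
$\gamma(g)$ at both ends of $(0,g)$, and $\vert\varphi_g''\vert\leq\gamma(g)$.

Given a corridor $C=S(s,b,g)$ and one of its walls, let $g^*$ be the width of
the other corridor having this wall, and put $g^*=0$ if there is none. Suppose
that the lemma fails. Exchanging the two corridors if necessary, we find with
positive probability a wall with $g^*<g$. By shear invariance we may require
that $s\in Q$. We treat upper walls $y_0=b+g$; for lower walls the function
$\psi$ below is reflected.

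As $y$ increases to $y_0$, $U_s''(y)$ tends to $\gamma(g)$. As $y$ decreases to
$y_0$ outside a null set, it tends to $\gamma(g^*)$. Both limits are uniform
over all $G$ so large that $\CC_G$ contains $C$ and its neighbor, if there is
one. When $g^*=0$ we use here that the widths of the corridors of slope $s$
which meet $S(s,y_0,\delta)$ tend to zero with $\delta$.

Fix $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=0$, $\psi'(0)=-1$, and $\psi\leq0$
on $[0,1]$. Put $\psi_\delta(y)=\delta\psi(y/\delta)$. The integrals of
$\psi_\delta''$ over $(-\delta,0)$ and $(0,\delta)$ are $-1$ and $1$, and
$\int\vert\psi_\delta''\vert$ does not depend on $\delta$. Hence as
$\delta\to0$, with the same uniformity in $G$,
\begin{equation}\label{5.1}
\int\Big(\psi_\delta(y)-U_s'(y_0+y)\psi_\delta'(y)
-U_s''(y_0+y)\psi_\delta''(y)\Big)dy\to\gamma(g)-\gamma(g^*)>0.
\end{equation}

Given $G_0>1$, $\alpha>0$ and $0<\delta<1/(2G_0)$, call $C\in\CC_{G_0}$
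\emph{marked} if the integral in \eqref{5.1} is at least $\alpha$ for all
integers $G\geq G_0$. This property is translation invariant. By countable
additivity we can fix $G_0$, $\alpha$ and $\delta$ so that the expected number
$\mu$ of marked corridors with $b\in[0,1]$ is positive.

For $t>0$, add $t\psi_\delta(y-g)$ to $\varphi_C(y)$ whenever $C$ is marked.
Condition \eqref{4.1} still holds. The functions added to a given $U_s$ have
disjoint supports. By Campbell's formula, $\LL$ therefore increases by at least
\begin{equation*}
\mu\big(2t\alpha-t^2\EE(\psi_\delta)\big).
\end{equation*}
For small $t$ this is a positive number independent of $G$. By \eqref{4.7} the
unperturbed $\LL$ tends to $I$, so for large $G$ the new family contradicts
Lemma \ref{L4.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.5}]
Consider the group
\begin{equation*}
\Lambda^*=\{w\in\R^3\,;\,w\cdot(p-p')\in\Z\mbox{ for all }p,p'\in\omega\}.
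\end{equation*}
It is discrete, because $\omega$ is not contained in a plane. By Lemma
\ref{L5.1}, every corridor belongs to a stack $S(s,b+jg,g)$, $j\in\Z$, of
corridors. All points of $\omega$ lie on the walls of this stack, and by
maximality each wall contains a point of $\omega$. Hence $w=(1,-s)/g$ is a
primitive element of $\Lambda^*$, and it determines the stack. By \eqref{1.3}
and \eqref{2.3}, the expected number of primitive elements of $\Lambda^*$ in a
Borel set $A\subset\{w_1>0\}$ is at least $\vert A\vert/\zeta(3)$.

The law of $\Lambda^*$ is $\SL_3(\R)$-invariant. The spaces of lines and of
planes through the origin carry no invariant probability measure. So almost
surely $\Lambda^*$ is either trivial or a lattice. Let $F$ be the second event.
On $F$, the set $\omega$ lies in a unique translate $\bar\omega$ of the lattice
dual to $\Lambda^*$. The covolume $\Delta$ of that lattice is at most one,
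since $\omega$ is simple and has density one.

Given $F$ and $\Delta$, the law of $\Lambda^*$ is the invariant probability
measure on lattices of covolume $1/\Delta$. By Siegel's formula, the expected
number above equals $\E(\Delta\mathbf 1_F)\vert A\vert/\zeta(3)$. Thus
$\E(\Delta\mathbf 1_F)\geq1$, which forces $\Pb(F)=1$ and $\Delta=1$ almost
surely. The stationary processes $\omega\subset\bar\omega$ now both have
intensity one, so they coincide. The law of $\omega$ is therefore an invariant
probability measure on $\ASL_3(\R)/\ASL_3(\Z)$, and there is only one such
measure.
\end{proof}

\section{The free path length among circular scatterers}

We return to the planar configuration $\PP$. Let $k_e$ be the rotation which
takes the velocity $e$ to $(0,1)$, and put
\begin{equation*}
\omega_\eps=a_\eps k_e\PP,\qquad a_\eps(x,v)=(x/\eps,\eps v).
\end{equation*}
This is a stationary process of intensity one. The inequality $\eps\tau_\eps>t$
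means that $\omega_\eps$ avoids a set which differs from $(-1,1)\times(0,t)$ by
a set of area $\pi\eps^2$. Hence
\begin{equation}\label{6.1}
\Phi_\eps(t)=\Pb\big(\omega_\eps((-1,1)\times(0,t))=0\big)+O(\eps^2).
\end{equation}
Let $\nu_\delta$ be the logarithmic mean, formed as in \eqref{1.1}, of the laws
of the processes $\omega_\eps$.

\begin{lem}\label{L6.1}
Every sequence $\delta\to0^+$ has a subsequence along which $\nu_\delta$
converges weakly to the law of a process $\omega\in\KK_2$. Along this
subsequence, \eqref{1.1} converges for every $t>0$ to
$\Pb\big(\omega((-1,1)\times(0,t))=0\big)$.
\end{lem}

\begin{proof}
The measures $\nu_\delta$ have intensity one, so they are tight. Let $\omega$
be a subsequential limit. It is stationary. Since
$a_\lambda\omega_\eps=\omega_{\lambda\eps}$, the map $a_\lambda$ changes
$\nu_\delta$ by $O_\lambda(1/\vert\ln\delta\vert)$ in total variation, and so
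preserves the law of $\omega$.

The law of $k_e\PP$ is invariant under rotations. Hence the law of
$\omega_\eps$ is invariant under
\begin{equation*}
u_{s,\eps}=\begin{pmatrix}\cos(\eps^2s)&\eps^{-2}\sin(\eps^2s)\\
-\eps^2\sin(\eps^2s)&\cos(\eps^2s)\end{pmatrix},
\end{equation*}
and $u_{s,\eps}\to u_s$ as $\eps\to0^+$. For $0\leq f\in C_c(\R^2)$ we get
\begin{equation*}
\big\vert\E e^{-\omega_\eps(f\circ u_s)}-\E e^{-\omega_\eps(f)}\big\vert
\leq\int\vert f\circ u_s-f\circ u_{s,\eps}\vert\to0.
\end{equation*}
Thus the law of $\omega$ is invariant under shears.

We now check \eqref{1.2}. Let $f\in C_c(\R^2)$ be real, put
$h(z)=\int f(y)f(y+z)\,dy$, and let $\rho$ be the measure attached to $\PP$ in
Lemma \ref{L2.1}. Then
\begin{equation}\label{6.2}
\E\,\omega_\eps(f)^2=\int f^2+\int h_\eps(\vert z\vert)\,\rho(dz),
\end{equation}
where
\begin{equation*}
h_\eps(r)=\frac1{2\pi}\int_0^{2\pi}
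h\Big(\frac{r\sin\alpha}\eps,\eps r\cos\alpha\Big)d\alpha.
\end{equation*}
One has $h_\eps(r)\ll\min(1,\eps/r)$, and $h_\eps(r)=0$ unless $r\ll1/\eps$.

Fix a small $y_0>0$. Since $\rho(\{0\})=0$, the region $\vert z\vert\leq1$
contributes $o(1)$ to the last integral in \eqref{6.2} as $\eps\to0^+$. Since
$\rho(B_R)\ll R^2$ for $R\geq1$, the region $1\leq\vert z\vert\leq y_0/\eps$
contributes $O(y_0)$. Uniformly for $y$ in compact subsets of $(0,\infty)$,
\begin{equation*}
\eps^{-2}h_\eps(y/\eps)\to\frac1{2\pi y}\int_\R\big(h(x,y)+h(x,-y)\big)dx.
\end{equation*}
By Lemma \ref{L2.1}, the contribution of the remaining region thus tends to the
integral of $h$ over $\{\vert v\vert\geq y_0\}$. Letting $y_0\to0$, we conclude
that
\begin{equation*}
\E\,\omega_\eps(f)^2\to\int f^2+\Big(\int f\Big)^2.
\end{equation*}
These second moments are also bounded for $0<\eps\leq1$. So the first moments
pass to the limit by uniform integrability, and Fatou's lemma gives the bound
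on the variance. Hence $\omega\in\KK_2$.

As $\omega$ has intensity one, it almost surely has no point on the boundary of
a given rectangle. The last assertion now follows from \eqref{6.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.1}]
Let $K=(-1,1)\times(0,1)$. By Lemma \ref{L6.1} there is $\omega\in\KK_2$ with
\begin{equation*}
\Phi(t)=\Pb\big(\omega((-1,1)\times(0,t))=0\big)
=\Pb\big(\omega(\sqrt t\,K)=0\big),
\end{equation*}
the second equality coming from the invariance under the maps $a_\lambda$. The
body $(K-K)^\circ=\{2\vert\xi\vert+\vert\eta\vert\leq1\}$ has area one.
Theorems \ref{T1.3} and \ref{T1.4} therefore give
\begin{equation*}
\lim_{t\to\infty}t\,\Phi(t)=\frac\kappa6\leq\frac1{6\zeta(2)}=\frac1{\pi^2}.
\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1.2}]
The formula for the integral is immediate. By stationarity,
$\Phi(t)-\Phi(t+h)$ is the probability that $\omega$ meets $(-1,1)\times(-h,0]$
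and avoids $(-1,1)\times(0,t)$. This does not increase with $t$, so $\Phi$ is
convex. For $0<\alpha<1$ we thus have
\begin{equation*}
\frac{\Phi(t)-\Phi((1+\alpha)t)}{\alpha t}\leq-\Phi'(t)
\leq\frac{\Phi((1-\alpha)t)-\Phi(t)}{\alpha t}.
\end{equation*}
After multiplication by $t^2$, the outer terms tend to $c/(1+\alpha)$ and
$c/(1-\alpha)$ as $t\to\infty$. Letting $\alpha\to0$ completes the proof.
\end{proof}

\end{document}
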